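\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{COR}[THM]{Corollary}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\0}{\varnothing}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\Forb}{\mathrm{Forb}}
\newcommand{\Fraisse}{Fra\"\i ss\'e}

\title{From dominoes to the undecidability of amalgamation\\ via signposted trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

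\begin{document}
\maketitle

\begin{abstract}
  We prove that no algorithm decides whether a class of finite relational structures given by finitely many
  forbidden substructures has the amalgamation property. We also prove that no algorithm decides whether
  there is a homogeneous structure which embeds finitely many prescribed finite structures and omits finitely
  many others. This is a negative solution to Lachlan's decision problem.
  Both results hold for one fixed finite signature of ternary relations, whereas amalgamation is known to be decidable
  for binary signatures. The same construction shows that every property which lies between strong
  amalgamation and weak amalgamation is undecidable.
\end{abstract}

\section{Introduction}

Amalgamation is the first test that a candidate for a structural Ramsey theorem has to pass.
Ne\v set\v ril and R\"odl~\cite{NR} observed that a Ramsey class with joint embedding has the
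amalgamation property, and Ma\v sulovi\'c and Zucker~\cite{MZ} showed that finite Ramsey degrees
still imply weak amalgamation. By \Fraisse's theorem, amalgamation classes are the ages of countable homogeneous
structures. For this reason Ne\v set\v ril's classification programme of Ramsey classes~\cite{Nes,HK}
rests on the programme of Lachlan and Cherlin to classify homogeneous structures.

Two decision problems measure how far such a classification can go.
The \emph{amalgamation problem} asks, for a finite set $\calB$ of finite relational structures,
whether the class of finite structures which omit all the members of $\calB$ has the amalgamation property.
\emph{Lachlan's problem} asks, for two finite sets $\calA$ and $\calB$ of finite structures, whether some homogeneous structure
embeds all the members of $\calA$ and no member of $\calB$. The question whether these problems are decidable
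goes back to the 1980s~\cite{Lachlan,KL}; see~\cite{Cherlin,Rydval} for recent accounts.

For binary signatures the amalgamation problem is decidable: two points can be joined in only boundedly many ways,
so a failure of amalgamation shows up in a diagram of bounded size. For arbitrary signatures,
with the class given by a universal sentence, Rydval~\cite{Rydval} proved that the problem is
$2\mathsf{NEXPTIME}$-hard. Two neighboring properties are known to be undecidable, namely
joint embedding~\cite{Braunfeld,BRS} and homogenizability~\cite{Rydval}.

In this paper we show that the amalgamation problem and Lachlan's problem are both undecidable,
already for one fixed signature of ternary relations. From an instance of the domino problem we compute
finite sets $\calA$ and $\calB$. If the instance is solvable, the structures omitting $\calB$ form a strong amalgamation
class which contains $\calA$. If it is not, this class fails even weak amalgamation, and no amalgamation
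class inside it contains $\calA$ (Theorem~\ref{thm.main}).

As in the hardness proof in~\cite{Rydval}, the two new points of an amalgamation diagram
are asked to solve a coloring problem posed by the base of the diagram. The difficulty is that the bases
must themselves form an amalgamation class, which rules out the usual encodings of grids.
Moreover, if that class has a finitely bounded Ramsey expansion, then
the method of canonical functions~\cite{BPT} reduces the coloring problem to a finite search.
So we need an amalgamation class with colorings that cannot be made canonical.

We construct such a class, the class of signposted trees, in Section~\ref{sec.trees}.
In Section~\ref{sec.heights} we show that each of its members can be oriented so as to support a counter,
and that on suitable members every orientation makes the counter run for a long time.
Two counters give the coordinates of a grid. In Section~\ref{sec.main} we use them to prove the main result, and then derive
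the undecidability statements as corollaries.

Several ingredients have antecedents. That an unavoidable orientation can produce unboundedly long paths in an
$\omega$-categorical structure was discovered by Evans, Hubi\v cka and Ne\v set\v ril~\cite{EHN}
(see~\cite{BHJN} for more recent obstructions to Ramsey expansions).
Our orientations imitate the choice of an end of a tree, as in Kwiatkowska's work on dendrites~\cite{Kwi}.
Axiom~(C) below is a discrete form of the Behrstock inequality from the projection axioms of~\cite{BBF}, and
trees whose nodes carry tree-like structures appear in the study of Jordan groups~\cite{BM,ABM}.
The only nontrivial result that the proofs use is Berger's theorem on the domino problem.

\section{Preliminaries}
\label{sec.prelim}

Let $\NN = \{0, 1, 2, \ldots\}$. Signatures are finite and relational. Structures are finite unless stated otherwise, and may be empty.
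We use the same letter for a structure and its underlying set, and treat subsets as induced substructures.
Graphs are undirected and have no loops. Classes of structures are closed under isomorphism, and
a class is \emph{hereditary} if it is closed under substructures.
By $\Forb(\calB)$ we denote the class of all structures into which no member of $\calB$ embeds.

An \emph{amalgam} of embeddings $f_1 : A \to B_1$ and $f_2 : A \to B_2$ is a structure $C$ together with embeddings
$g_i : B_i \to C$ such that $g_1 f_1 = g_2 f_2$. It is \emph{strong} if $g_1(B_1) \cap g_2(B_2) = g_1 f_1(A)$.
A class $\KK$ has the \emph{(strong) amalgamation property} if every such diagram in $\KK$ has a (strong) amalgam in $\KK$.
The case $A = \0$ is the \emph{joint embedding property}. The class has the \emph{weak amalgamation property} if every $A \in \KK$
has an extension $B \in \KK$ such that any two extensions of $B$ in $\KK$ have an amalgam over $A$ in $\KK$.

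A \emph{(strong) amalgamation class} is a nonempty hereditary class with the (strong) amalgamation property.
By the usual induction, to verify strong amalgamation for a hereditary class it suffices to consider
$B_1 = A \cup \{v\}$ and $B_2 = A \cup \{w\}$.

Let $B \in \KK$ be the union of two subsets $B_1$ and $B_2$. We say that $B$ is \emph{forced in $\KK$ by $B_1$ and $B_2$} if
every map from $B$ to a member of $\KK$ whose restrictions to $B_1$ and $B_2$ are embeddings is itself an embedding.

\begin{LEM}\label{lem.forced}
  Assume that $B$ is forced in $\KK$ by $B_1$ and $B_2$. Then every amalgamation class $\HH \subseteq \KK$ which contains
  $B_1$ and $B_2$ contains $B$.
\end{LEM}
\begin{proof}
  An amalgam $C \in \HH$ of $B_1$ and $B_2$ over $B_1 \cap B_2$ yields a map $B \to C$ which is an embedding on $B_1$ and on $B_2$.
  So $B$ embeds into $C$, and $\HH$ is hereditary.
\end{proof}

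Let $k \ge 3$. A class $\KK$ is \emph{$k$-bounded} if all the relation symbols have arity at most $k$ and a structure belongs
to $\KK$ if and only if all of its substructures with at most $k$ elements do. In that case $\KK = \Forb(\calB)$, where $\calB$ lists
the structures with at most $k$ elements which are not in $\KK$. We say that a hereditary class $\KK$ is
\emph{determined by triples} if two members of $\KK$ with the same underlying set are equal as soon as they agree on all subsets with
at most three elements.

For a signature $\Theta$ let $\Theta'$ consist of one ternary symbol for each atomic $\Theta$-formula in the variables
$x_1, x_2, x_3$. Every $\Theta$-structure $A$ defines a $\Theta'$-structure $A'$ on the same set.

\begin{LEM}\label{lem.ternary}
  Let $\KK$ be a $k$-bounded class of $\Theta$-structures which is determined by triples. Then $\KK' = \{A' : A \in \KK\}$ is $k$-bounded,
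  and for $A, B \in \KK$ the embeddings $A \to B$ are precisely the embeddings $A' \to B'$.
\end{LEM}
\begin{proof}
  The operation $A \mapsto A'$ commutes with isomorphisms and with taking substructures. It is injective on $\KK$ because
  $A'$ determines all the substructures of $A$ with at most three elements. This proves the statement about embeddings.
  Now let $C$ be a $\Theta'$-structure in which every subset $S$ with at most $k$ elements is of the form $A_S'$ with $A_S \in \KK$.
  By injectivity the structures $A_S$ agree on intersections. So they are the substructures of one $\Theta$-structure $A$.
  Then $A \in \KK$ and $A' = C$.
\end{proof}

A \emph{domino instance} consists of an integer $m \ge 2$ and a set $\calF$ of $m \times m$ matrices with entries in $\{0,1\}$.
It is \emph{solvable} if there is an array $\omega : \NN^2 \to \{0,1\}$ in which no member of $\calF$ occurs as a contiguous submatrix.
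By K\H onig's lemma, if $\calF$ is not solvable then there is an $n$ such that every $n \times n$ matrix over $\{0,1\}$ has a contiguous
submatrix in $\calF$.

\begin{THM}\cite{Berger}\label{thm.berger}
  Solvability of domino instances is undecidable. More precisely, it is $\Pi^0_1$-complete.
\end{THM}

The theorem is usually stated for Wang tiles, so let us recall the translation.
Given tiles $1, \ldots, s$, let $b = s + 4$ and code the tile $i$ by the $b \times b$ block which has ones in positions $0$, $1$ and $i+2$
of its first row, and zeros elsewhere. Let $m = 3b$ and forbid the matrices which do not occur in the code of a correctly tiled
$4 \times 4$ square. Two consecutive ones in a row occur only at the start of a block. Hence, up to a shift,
the solutions are the codes of correct tilings.

\section{Compasses and signposted trees}
\label{sec.trees}

Let $V$ be a finite graph with adjacency relation $\sim$. Assume that for each $u \in V$ the set of neighbors of $u$
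is partitioned into classes, called the \emph{directions at $u$}. For $u \sim v$ let $uv$ denote the direction at $u$ which contains $v$.
We say that $u$ \emph{separates} $v$ and $w$ if $u \sim v$, $u \sim w$ and $uv \ne uw$. Such a structure is a \emph{compass} if
\begin{description}
  \item[(C)] whenever $u$ separates $v$ and $w$, we have $v \sim w$, $vw = vu$ and $wv = wu$.
\end{description}
The motivating example is the vertex set of a graph-theoretic tree, where $u \sim v$ for all $u \ne v$ and the directions at $u$
are the components that remain when $u$ is removed. Every subset of a compass is a compass.

\begin{LEM}\label{lem.compass-ap}
  Let $V \cup \{v\}$ and $V \cup \{w\}$ be compasses which agree on $V$, where $v, w \notin V$ are distinct.
  Then they extend to a compass on $V \cup \{v, w\}$ in which every direction that contains both $v$ and $w$ meets $V$.
\end{LEM}
\begin{proof}
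  For $u \in V$ adjacent to both $v$ and $w$ we put $uv = uw$ if and only if there is an $a \in V$ with $uv = ua$ and $ua = uw$.
  This defines the directions at all $u \in V$. Let $S$ be the set of those $u \in V$ which separate $v$ and $w$.
  Axiom~(C) has to be checked only for triples $\{a, v, w\}$. If $S = \0$ we leave $v$ and $w$ nonadjacent, and
  then no element of such a triple separates the other two. So assume that $S \ne \0$.

  \medskip

  Claim. Let $u \in S$ and $a \in V$. If $v$ separates $u$ and $a$, then $a \sim w$, $aw = av$ and $wa = wu$.

  Proof. By (C) in $V \cup \{v\}$ we have $u \sim a$, $ua = uv$ and $au = av$. Since $uv \ne uw$, it follows that $u$ separates $a$ and $w$.
  By (C) in $V \cup \{w\}$ we have $a \sim w$, $aw = au$ and $wa = wu$. This proves the Claim.

  \medskip

  In the Claim $a \notin S$, because $aw = av$. So $v$, which is adjacent to all the elements of $S$, separates no two of them.
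  Therefore $S$ lies in a single direction at $v$ and, by symmetry, in a single direction at $w$.
  We make $v$ and $w$ adjacent and put $vw = vu$ and $wv = wu$ for $u \in S$.
  If $a$ separates $v$ and $w$ then (C) holds by this definition. If $v$ separates $w$ and $a$ then it separates $u$ and $a$ for $u \in S$,
  and the Claim gives $a \sim w$, $aw = av$ and $wa = wu = wv$. The case where $w$ separates $v$ and $a$ is symmetric.
\end{proof}

\begin{LEM}\label{lem.compass-choice}
  In every compass one can choose a direction $\lambda(u)$ at each nonisolated vertex $u$ so that
  $\lambda(u) = uv$ or $\lambda(v) = vu$ whenever $u \sim v$.
\end{LEM}
\begin{proof}
  Order the vertices linearly, let $u'$ be the least neighbor of $u$, and put $\lambda(u) = uu'$.
  Suppose that $u \sim v$, $uu' \ne uv$ and $vv' \ne vu$. Since $u$ separates $u'$ and $v$, we have $v \sim u'$ and $vu' = vu \ne vv'$.
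  So $u'$ is a neighbor of $v$ other than $v'$, whence $v' < u'$. By symmetry $u' < v'$, a contradiction.
\end{proof}

From now on a \emph{tree} is a finite poset $T$ which is empty or has a greatest element, and in which the elements above any given
element form a chain. Its elements are \emph{nodes} and its minimal elements are \emph{leaves}. Any two nodes $s, t$ have a join $s \vee t$.
If $t$ is not a leaf then $x \vee y < t$ is an equivalence relation on the leaves below $t$. Its classes are the \emph{cones at $t$}.
Distinct leaves $x$ and $y$ lie in different cones at $x \vee y$.

Assume that for each node $t$ which is not a leaf we are given a compass on the set of cones at $t$.
For distinct leaves $x, y$ we write $x \sim y$ if their cones at $x \vee y$ are adjacent. In that case the \emph{signpost} from $x$ to $y$
is the triple
$$
  \delta(x, y) = (t, U, D),
$$
where $t = x \vee y$, $U$ is the cone at $t$ which contains $x$, and $D$ is the direction at $U$ which contains the cone of $y$.
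A \emph{signposted tree} is a tree with such compasses and with a node $p(x,y)$, called a \emph{pointer}, for each ordered pair
of leaves $x \sim y$, subject to the following conditions:
\begin{description}
  \item[(D1)] $x < p(x,y) < x \vee y$;
  \item[(D2)] if $\delta(x,y) = \delta(x',y')$ then $p(x,y)$ and $p(x',y')$ are equal or incomparable;
  \item[(D3)] every node is of the form $x \vee y$ (possibly with $x = y$) or $p(x,y)$ for some leaves $x, y$.
\end{description}

\begin{LEM}\label{lem.pointer}
  Let $x \sim y$ be leaves of a signposted tree.

  $(a)$ If $\delta(x,z) = \delta(x,y)$ then $p(x,z) = p(x,y)$.

  $(b)$ If $x'$ is a leaf below $p(x,y)$ then $x' \sim y$, $\delta(x',y) = \delta(x,y)$ and $p(x',y) = p(x,y)$.
\end{LEM}
\begin{proof}
  In $(b)$ we have $x \vee x' \le p(x,y) < x \vee y$, so $x$ and $x'$ lie in the same cone at $x \vee y$. This gives $x' \sim y$ and
  $\delta(x',y) = \delta(x,y)$. In both $(a)$ and $(b)$ the two pointers lie above a common leaf. So they are comparable,
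  and hence equal by (D2).
\end{proof}

Let us call the expressions $x \vee y$ and $p(x,y)$ \emph{terms}. A signposted tree defines a relational structure on its set of leaves $X$.
The relations are $x \sim y$, the ternary relation $\delta(x,y) = \delta(x,z)$, and the four quaternary relations
$s(x,y) \le s'(x',y')$ where $s$ and $s'$ are terms. A relation is false if it involves an undefined signpost or pointer.
Let $\DD$ be the class of all the structures obtained in this way.

By (D3), the signposted tree can be recovered from the structure $X$. A subset $Y \subseteq X$ corresponds to the
tree whose nodes are the values of terms on $Y$. This set of nodes is closed under joins, since the join of two incomparable nodes
is the join of any two leaves below them. The cones in the smaller tree are the nonempty traces on $Y$ of the original cones,
and the compasses are induced. So $\DD$ is hereditary.

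\begin{PROP}\label{prop.bounded}
  The class $\DD$ is $6$-bounded and determined by triples.
\end{PROP}
\begin{proof}
  A structure $X$ belongs to $\DD$ if and only if the following conditions hold.
  \begin{itemize}
    \item The relation $\sim$ is a graph, and the quaternary relations describe a preorder on the formal terms $x \vee y$
      (for all $x,y$) and $p(x,y)$ (for $x \sim y$).
    \item In the quotient poset any two elements above a third one are comparable. The terms $x \vee x$ are distinct minimal elements,
      and we identify them with the points of $X$. The term $x \vee y$ is the join of $x$ and $y$, and (D1) holds.
    \item For each $x$ the ternary relation is an equivalence relation on the neighbors of $x$, and it implies $x \vee y = x \vee z$.
      This relation and $\sim$ do not change when the arguments are replaced by points from the same cones at $x \vee y$.
    \item The resulting structures on cones satisfy (C), and (D2) holds.
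  \end{itemize}
  Each of these conditions is a conjunction of universal statements about at most six points. So $\DD$ is $6$-bounded.

  It remains to show that the truth of $s(x,y) \le s'(x',y')$ is determined by triples. Put $t = s'(x',y')$.
  The set $\{x, x', y'\}$ determines whether $x \le t$. If this fails then $s(x,y) \not\le t$. So let $x \le t$.
  If $t = x' \vee y'$ then $t$ is the larger of $x \vee x'$ and $x \vee y'$, and $\{x, x', y'\}$ determines which one is larger.
  If $t = p(x',y')$ then $t = p(x,y')$ by Lemma~\ref{lem.pointer}~$(b)$. In either case the comparison of $s(x,y)$ with $t$
  takes place in $\{x,y,x'\}$ or in $\{x,y,y'\}$.
\end{proof}

\begin{THM}\label{thm.D-ap}
  $\DD$ is a strong amalgamation class.
\end{THM}
\begin{proof}
  Let $X \cup \{v\}$ and $X \cup \{w\}$ be members of $\DD$ which agree on $X$. We refer to them as the first and the second \emph{factor}.
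  If $X = \0$ we take two nonadjacent leaves below a root. So let $X \ne \0$, and let $T_0$, $T_1$ and $T_2$ be the trees of $X$ and of
  the two factors, where $T_1 \cap T_2 = T_0$. We construct the tree, the compasses and the pointers of the amalgam in this order.

  \medskip

  Step 1. Call a node of $T_1$ or $T_2$ \emph{private} if no point of $X$ lies below it. The private nodes of $T_1$ form a chain which starts at $v$
  and ends immediately below a nonprivate node $v^*$. Define $w^*$ in $T_2$ in the same way.
  Since $T_0$ is closed under joins, every nonprivate node of $T_i \setminus T_0$ has a largest node $t \in T_0$ below it.
  The nodes of $T_i \setminus T_0$ which belong to a given $t$ form a chain that lies above $t$ and below all the larger nodes of $T_0$.

  To obtain a tree $T$ on $T_1 \cup T_2$, insert both of these chains immediately above $t$, for each $t \in T_0$,
  putting the chain from $T_1$ below the chain from $T_2$. Then attach the two private chains as new branches below $v^*$ and $w^*$.
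  The leaves of $T$ are $X \cup \{v,w\}$, and the inclusions $T_i \subseteq T$ preserve joins.
  Private nodes of $T_1$ are incomparable with private nodes of $T_2$. Moreover $v \vee w = v^* \vee w^*$ has a point of $X$ below it, so
  \begin{equation}\label{eq.cone}
    \text{every cone which contains both $v$ and $w$ meets $X$.}
  \end{equation}

  \medskip

  Step 2. Let $t \in T$ be a node which is not a leaf. The cones at $t$ which meet the first factor carry a compass:
  if $t \in T_1$ it comes from the first factor, and otherwise there is at most one such cone.
  The same holds for the second factor. By~\eqref{eq.cone} the two compasses intersect precisely in the set $V$ of cones which meet $X$.
  They agree on $V$, because either $t \in T_0$ or $|V| \le 1$. The only possible cones outside $V$ are $\{v\}$ and $\{w\}$.
  If both are cones at $t$ we apply Lemma~\ref{lem.compass-ap}. Otherwise one compass contains the other and we take the larger one.
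  This defines $\sim$ and $\delta$ on $X \cup \{v,w\}$. Within each factor, adjacency and equality of signposts are unchanged.

  \medskip

  Claim 1. If $\delta(x,y) = \delta(x',y')$ where $x,y$ are in the first factor and $x',y'$ are in the second,
  then this signpost equals $\delta(a,b)$ for some $a, b \in X$.

  Proof. Let the signpost be $(t,U,D)$. The cone $U$ contains $x$ and $x'$, so it meets $X$ by~\eqref{eq.cone}.
  The direction $D$ contains the cones of $y$ and $y'$. If neither of them meets $X$ then they are $\{v\}$ and $\{w\}$,
  and $D$ contains a cone which meets $X$ by Lemma~\ref{lem.compass-ap}. So we can choose $a \in U \cap X$, and $b \in X$ in a cone from $D$.
  This proves Claim~1.

  \medskip

  Step 3. We keep the pointers of the two factors. For a signpost $\alpha$ let $P(\alpha)$ be the set of all $p(x,y)$ such that
  $x$ and $y$ lie in a common factor and $\delta(x,y) = \alpha$.

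  \medskip

  Claim 2. Each $P(\alpha)$ is an antichain.

  Proof. It suffices to compare $s = p(x,y)$ from the first factor with $s' = p(x',y')$ from the second.
  By Claim~1, $\alpha = \delta(a,b)$ with $a, b \in X$. If $s$ and $s'$ are both private then they are incomparable.
  Otherwise, say, $c \le s$ for some $c \in X$. Then $c$ lies in the same cone as $x$ and $a$ at $x \vee y$, so $\delta(c,b) = \alpha$.
  By Lemma~\ref{lem.pointer} in the first factor $s = p(c,y) = p(c,b)$. Now (D2) in the second factor applies to $p(c,b)$ and $s'$.
  This proves Claim~2.

  \medskip

  If $v \not\sim w$ we are done. Otherwise let $\alpha = \delta(v,w)$. If some node of $P(\alpha)$ lies above $v$, let $p(v,w)$ be that node.
  If there is none, insert a new node immediately above $v$ and let it be $p(v,w)$. The new node is incomparable with all the nodes of $P(\alpha)$.
  There is only one cone at it, and its insertion changes no joins and no other cones. In both cases (D1) holds and
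  $P(\alpha) \cup \{p(v,w)\}$ is an antichain. Define $p(w,v)$ in the same way. The two choices do not interfere because
  $\delta(w,v) \ne \delta(v,w)$. Now (D1)--(D3) hold, and the resulting structure on $X \cup \{v,w\}$ extends both factors.
\end{proof}

\section{Heights and binary trees}
\label{sec.heights}

An \emph{orientation} of $X \in \DD$ is a set $\Sigma$ of ordered pairs of adjacent points which contains at least one of
$(x,y)$ and $(y,x)$ whenever $x \sim y$. The following lemma provides the counter.

\begin{LEM}\label{lem.height}
  For every $X \in \DD$ there exist an orientation $\Sigma$ and a function $h : X^2 \to \NN$ such that
  $$
    (x,y) \in \Sigma \text{ and } p(x,y) = x \vee z \quad\Longrightarrow\quad h(x,y) = h(x,z) + 1.
  $$
\end{LEM}
\begin{proof}
  For the compass at each node $t$ choose $\lambda_t$ as in Lemma~\ref{lem.compass-choice}. Let $(x,y) \in \Sigma$ if $\delta(x,y)$ is of
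  the form $(t, U, \lambda_t(U))$. This is an orientation.

  Fix $x \in X$. For a node $t \ge x$ put $f_x(t) = p(x,y)$ if there is a $y$ with $(x,y) \in \Sigma$ and $x \vee y = t$.
  All such $y$ give the same signpost $\delta(x,y)$, so $f_x$ is a well defined partial function by Lemma~\ref{lem.pointer}~$(a)$.
  By (D1) we have $x < f_x(t) < t$. Hence we can define $h_x$ on the chain of nodes above $x$ by recursion:
  $h_x(t) = h_x(f_x(t)) + 1$ if $f_x(t)$ is defined, and $h_x(t) = 0$ otherwise. Put $h(x,y) = h_x(x \vee y)$.
\end{proof}

For $n \ge 1$ we define $X_n \in \DD$ as follows. Take the tree of binary words of length at most $n$, in which every word lies
below its prefixes, and attach one leaf below each word of length $n$. At each word of length less than $n$ there are two cones,
and we make them adjacent. So any two distinct leaves are adjacent. Let $p(x,y)$ be the node immediately below $x \vee y$
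on the way to $x$. Conditions (D1)--(D3) are clear.

\begin{LEM}\label{lem.chain}
  For every orientation $\Sigma$ of $X_n$ there are $x, y_0, \ldots, y_{n-1} \in X_n$ such that $(x,y_i) \in \Sigma$ and
  $x \vee y_i$ is a word of length $n - 1 - i$ for all $i < n$. In particular, $p(x,y_i) = x \vee y_{i-1}$ for $1 \le i < n$.
\end{LEM}
\begin{proof}
  We use induction on $n$, the case $n = 1$ being trivial. For $n > 1$ the two cones at the root are copies of $X_{n-1}$.
  The induction hypothesis gives $x, y_0, \ldots, y_{n-2}$ in one of them and $x', y'_0, \ldots, y'_{n-2}$ in the other.
  By symmetry we may assume that $(x,x') \in \Sigma$. Put $y_{n-1} = x'$.
\end{proof}

For Lachlan's problem we also need to know that amalgamation cannot avoid the structures $X_n$.

\begin{LEM}\label{lem.Xn-forced}
  Every $Y \subseteq X_n$ with at least four elements is forced in $\DD$ by two of its proper subsets.
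\end{LEM}
\begin{proof}
  Let $Y_0$ and $Y_1$ be the two cones of $Y$ at the node $\bigvee Y$, where $|Y_0| \ge |Y_1|$.
  If $|Y_1| \ge 2$ choose distinct $a, v \in Y_0$ and distinct $b, w \in Y_1$.
  If $|Y_1| = 1$ let $b = w$ be its element and choose distinct $a, a', v \in Y_0$ with $a \vee a' = \bigvee Y_0$. In $Y$ we have
  \begin{equation}\label{eq.forced}
    a \sim b, \qquad \textstyle\bigvee Y_0 \le p(a,b), \qquad \bigvee Y_1 \le p(b,a).
  \end{equation}

  Let $f$ be a map from $Y$ to a member of $\DD$ which is an embedding on $Y \setminus \{v\}$ and on $Y \setminus \{w\}$.
  In particular, it is an embedding on $Y_0$ and on $Y_1$. Moreover, \eqref{eq.forced} holds for the images under $f$,
  and each of the two inequalities is strict there if and only if it is strict in $Y$.
  In the first case this is because $Y_0 \cup \{b\}$ misses $w$ and $Y_1 \cup \{a\}$ misses $v$.
  In the second case it is because $\bigvee f(Y_0) = f(a) \vee f(a')$ and $\{a, a', b\}$ misses $v$.

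  Now, in any signposted tree, \eqref{eq.forced} implies that $Y_0$ and $Y_1$ lie in two different adjacent cones at $a \vee b$.
  By Lemma~\ref{lem.pointer} it also implies that $p(x,y) = p(a,b)$ and $p(y,x) = p(b,a)$ for all $x \in Y_0$ and $y \in Y_1$.
  So the structure on $Y_0 \cup Y_1$ is determined by the structures on $Y_0$ and $Y_1$ together with the information
  which of the two inequalities are strict. Therefore $f$ is an embedding.
\end{proof}

\section{The Main Result}
\label{sec.main}

The positions in our grids will be quadruples of points. In order to keep the arity low we let single elements stand for quadruples.

Let $X \in \DD$, let $Z$ be a finite set, and assign to each $z \in Z$ a quadruple from $X^4$, the \emph{coordinates} of $z$.
Different elements may have the same coordinates. We turn $Z$ into a structure as follows. For each relation $R$ of $\DD$, including equality,
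and each choice of indices $i_1, \ldots, i_r \in \{1,2,3,4\}$, where $r$ is the arity of $R$, there is a relation which holds for
$(z_1, \ldots, z_r)$ if $R$ holds for the $i_1$-th coordinate of $z_1$, \dots, the $i_r$-th coordinate of $z_r$.
Let $\QQ$ be the class of all such structures. A member of $\QQ$ determines the structure on its set of coordinates up to a canonical isomorphism.

\begin{LEM}\label{lem.Q}
  $\QQ$ is a $6$-bounded strong amalgamation class which is determined by triples.
\end{LEM}
\begin{proof}
  A structure $Z$ belongs to $\QQ$ if and only if the relations that come from equality define an equivalence relation on $Z \times \{1,2,3,4\}$,
  the other relations are invariant under replacing one argument by an equivalent one, and the quotient belongs to $\DD$.
  By Proposition~\ref{prop.bounded} these conditions involve at most six elements of $Z$ at a time.
  Any three coordinates come from at most three elements, so $\QQ$ is determined by triples because $\DD$ is.
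  To amalgamate $Z_1$ and $Z_2$ over $Z_0 = Z_1 \cap Z_2$, amalgamate their sets of coordinates over that of $Z_0$ by Theorem~\ref{thm.D-ap},
  and let every element of $Z_1 \cup Z_2$ keep its coordinates.
\end{proof}

An element of $Z \in \QQ$ is a \emph{marker} if its four coordinates are equal, and a \emph{cell} otherwise.
A \emph{board} is a member of $\QQ$ together with an arbitrary graph $E$ on its set of cells.

Fix a domino instance $\calF$ with matrices of size $m$. A \emph{good labeling} of a set $Y$ of cells in a board consists of three maps
$\sigma, \tau, \kappa : Y \to \{0,1\}$ which satisfy the following conditions, where $*$ stands for an arbitrary coordinate.
\begin{description}
  \item[(L1)] Let $z, z' \in Y$ be $E$-adjacent and let $x \sim y$. If $z$ and $z'$ have coordinates $(x,y,*,*)$ and $(y,x,*,*)$
    then $\sigma(z) = 1$ or $\sigma(z') = 1$. If they have coordinates $(*,*,x,y)$ and $(*,*,y,x)$ then $\tau(z) = 1$ or $\tau(z') = 1$.
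  \item[(L2)] Let $z_{ij} \in Y$, $0 \le i,j < m$, be pairwise $E$-adjacent cells with coordinates $(x, y_i, x', y'_j)$ and with
    $\sigma(z_{ij}) = \tau(z_{ij}) = 1$. Assume that $p(x,y_i) = x \vee y_{i-1}$ and $p(x',y'_j) = x' \vee y'_{j-1}$ for $1 \le i,j < m$.
    Then the matrix $(\kappa(z_{ij}))$ is not in $\calF$.
\end{description}
The restriction of a good labeling to a subset is good. Note also that every instance of (L1) and (L2) concerns a clique of $E$.

For $n \ge 1$ let $Z_n$ be the following board with coordinates in $X_n$. It has one marker for each point of $X_n$,
and one cell for each quadruple $(x,y,x',y')$ with $x \ne y$ and $x' \ne y'$. For $x \ne y$ let the \emph{kind} of $(x,y)$ consist of
the last letter of the word $p(x,y)$ and the length of the word $x \vee y$ modulo $m$.
The kind of the cell $(x,y,x',y')$ consists of the kinds of $(x,y)$ and $(x',y')$. Two cells are $E$-adjacent if and only if their kinds are different.
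Since there are at most $4m^2$ kinds of cells, the cliques of $E$ have at most $4m^2$ elements, regardless of $n$.

\begin{PROP}\label{prop.labeling}
  $(a)$ If $\calF$ is solvable then every set of cells in every board has a good labeling.

  $(b)$ If $\calF$ is not solvable then, for some $n$, the set of all the cells of $Z_n$ has no good labeling.
\end{PROP}
\begin{proof}
  $(a)$ Let $\omega$ be a solution of $\calF$, and let $\Sigma$ and $h$ be given by Lemma~\ref{lem.height} for the set of coordinates of the board.
  For a cell $z$ with coordinates $(x,y,x',y')$ put $\sigma(z) = 1$ if and only if $(x,y) \in \Sigma$,
  put $\tau(z) = 1$ if and only if $(x',y') \in \Sigma$, and let
  $$
    \kappa(z) = \omega(h(x,y), h(x',y')).
  $$
  Then (L1) holds because $\Sigma$ is an orientation. In the situation of (L2) we have $h(x,y_i) = h(x,y_0) + i$ and
  $h(x',y'_j) = h(x',y'_0) + j$, so $(\kappa(z_{ij}))$ is a contiguous submatrix of $\omega$.

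  $(b)$ Choose $n$ so that every $n \times n$ matrix over $\{0,1\}$ has a contiguous submatrix in $\calF$, and suppose that
  $(\sigma,\tau,\kappa)$ is a good labeling of the cells of $Z_n$. Let $\Sigma$ be the set of pairs $(x,y)$, $x \ne y$, such that
  $\sigma = 1$ on all the cells $(x,y,*,*)$. The pairs $(x,y)$ and $(y,x)$ are of different kinds, so $\Sigma$ is an orientation by (L1).
  In the same way $\tau$ defines an orientation $\Sigma'$. Apply Lemma~\ref{lem.chain} to get $x, y_0, \ldots, y_{n-1}$ for $\Sigma$ and
  $x', y'_0, \ldots, y'_{n-1}$ for $\Sigma'$, and let $z_{ij}$ be the cell $(x,y_i,x',y'_j)$.
  The cells in any contiguous $m \times m$ block of this array are of pairwise different kinds, so (L2) applies to them.
  Hence the $n \times n$ matrix $(\kappa(z_{ij}))$ has no contiguous submatrix in $\calF$, a contradiction.
\end{proof}

We now define a class $\KK(\calF)$ in which amalgamation requires good labelings. A member of $\KK(\calF)$ is partitioned by unary relations
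into a \emph{board}, a set of \emph{witnesses} and a set of \emph{observers}. It carries the following structure and nothing else.
\begin{description}
  \item[(K1)] The board is a board in the sense defined above.
  \item[(K2)] The witnesses are linearly ordered. Each witness $q$ comes with two sets of cells $L(q)$ and $R(q)$,
    and no edge of $E$ joins a cell from $L(q)$ to a cell from $R(q)$.
  \item[(K3)] Some observers are \emph{initial} and some are \emph{red}. There is a graph of \emph{links} on the observers, and a
    binary relation $c \to d$ which can hold only for linked observers. No two initial observers are linked, and if $c \to d$ then $d$ is not initial.
    If $c,d,e$ are pairwise linked then we have neither $d \leftarrow c \to e$ nor $d \to c \leftarrow e$.
  \item[(K4)] Each observer $c$ comes with a set of cells $N(c)$. Each ordered pair $(c,d)$ of distinct observers which are not linked
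    comes with a good labeling of $N(c) \cap N(d)$.
\end{description}
The sets $L(q)$, $R(q)$ and $N(c)$ are recorded by binary relations. The labelings are recorded by three ternary relations,
which hold for $(c,d,z)$ exactly when the corresponding label of $z$ is defined and equals~1.
The signature does not depend on $\calF$. By Lemma~\ref{lem.Q} the class $\KK(\calF)$ is determined by triples and $(m^2+2)$-bounded.
Membership in $\KK(\calF)$ is decidable uniformly in $\calF$.

The heart of the construction is (K4). The witnesses are there for Lachlan's problem, and the links for weak amalgamation.

\begin{THM}\label{thm.main}
  There exist a finite signature $\Theta$ of ternary relation symbols and an algorithm which, given a domino instance $\calF$,
  computes finite sets $\calA$ and $\calB$ of finite $\Theta$-structures with the following properties.
  The class $\Forb(\calB)$ contains $\calA$ and has the joint embedding property, and:

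  $(a)$ if $\calF$ is solvable then $\Forb(\calB)$ is a strong amalgamation class;

  $(b)$ if $\calF$ is not solvable then there is no amalgamation class $\HH$ such that $\calA \subseteq \HH \subseteq \Forb(\calB)$;

  $(c)$ if $\calF$ is not solvable then $\Forb(\calB)$ does not have the weak amalgamation property.
\end{THM}
\begin{proof}
  Let $\KK = \KK(\calF)$ and let $\calA$ list the members of $\KK$ with at most $20m^2 + 3$ elements.
  We prove the statements for $\KK$ in place of $\Forb(\calB)$. The theorem then follows by passing to the class $\KK'$ of Lemma~\ref{lem.ternary},
  which has the same embeddings, and letting $\calB$ list the structures with at most $m^2+2$ elements which are not in $\KK'$.

  \medskip

  Step 1. We prove $(a)$ and the joint embedding property.
  Assume that $\calF$ is solvable, and let $B_1, B_2 \in \KK$ agree on $B_0 = B_1 \cap B_2$.
  We define a structure on $B_1 \cup B_2$. Amalgamate the underlying members of $\QQ$ strongly, by Lemma~\ref{lem.Q},
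  and extend the two orders on witnesses to a linear order. For all the other relations take unions.
  Finally, for observers $c \in B_1 \setminus B_0$ and $d \in B_2 \setminus B_0$, give $(c,d)$ and $(d,c)$ a good labeling of $N(c) \cap N(d)$,
  which exists by Proposition~\ref{prop.labeling}~$(a)$.

  A violation of (K2) or (K3) would consist of elements any two of which are related by one of the relations for which we took unions.
  So it would lie in $B_1$ or in $B_2$. To check (K4) let $c, d$ be distinct observers in $B_1$, say, which are not linked.
  If one of them is outside $B_0$ then $N(c) \cap N(d)$ and its labeling are the same as in $B_1$.
  If both are in $B_0$ then the labeling is the union of two good labelings which agree on $B_0$.
  It is good because every clique of $E$ lies in $B_1$ or in $B_2$. This proves $(a)$.

  If $B_0 = \0$ then the only new labelings are labelings of the empty set. So $\KK$ has the joint embedding property for every $\calF$.

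  \medskip

  For the rest of the proof assume that $\calF$ is not solvable, and fix $n$ as in Proposition~\ref{prop.labeling}~$(b)$.

  \medskip

  Step 2. We prove $(b)$. Suppose that $\HH$ is an amalgamation class with $\calA \subseteq \HH \subseteq \KK$.

  \medskip

  Claim 1. Every set $M$ of markers of $Z_n$ belongs to $\HH$.

  Proof. For $|M| \le 3$ this follows from $\calA \subseteq \HH$. The structure on a set of markers is determined by the structure
  on their coordinates, and conversely. So, by Lemma~\ref{lem.Xn-forced}, every larger $M$ is forced in $\KK$ by two proper subsets.
  Claim~1 follows by induction from Lemma~\ref{lem.forced}.

  \medskip

  Let $\GG$ consist of those $B \in \KK$ which have at most one observer, and whose board is a substructure of $Z_n$
  that contains the markers of all the coordinates of its cells. There is no restriction on witnesses.

  \medskip

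  Claim 2. $\GG \subseteq \HH$.

  Proof. We use induction on the number of cells of $B \in \GG$ and, for a fixed number of cells, on the number of witnesses.

  Assume first that $B$ has more than $4m^2$ cells. Then two distinct cells $v, w$ are not $E$-adjacent.
  Extend $B$ to $B^+ \in \GG$ by adding a new largest witness $q$ with $L(q) = \{v\}$ and $R(q) = \{w\}$.
  Both $B^+ \setminus \{v\}$ and $B^+ \setminus \{w\}$ belong to $\GG$ and have fewer cells than $B$, so they belong to $\HH$.
  Let us show that they force $B^+$. Let $f$ be a map from $B^+$ to a member of $\KK$ which is an embedding on both sets.
  Then $f(v) \in L(f(q))$ and $f(w) \in R(f(q)) \setminus L(f(q))$. So $f(v)$ and $f(w)$ are distinct and, by (K2), not $E$-adjacent.
  Both sets contain all the markers of $B$, and the coordinates of each cell are identified by its relations to markers.
  So $f$ preserves and reflects all the relations of $\QQ$. No other relation involves two cells, so $f$ is an embedding.
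  By Lemma~\ref{lem.forced} we have $B^+ \in \HH$, whence $B \in \HH$.

  Assume next that $B$ has at least three witnesses. Let $v$ be the least and $w$ the greatest one.
  The only relation that involves two witnesses is the order, and $v < w$ is implied by any witness between them.
  So $B$ is forced by $B \setminus \{v\}$ and $B \setminus \{w\}$, and these belong to $\HH$ by the induction hypothesis.

  Finally, assume that $B$ has at most $4m^2$ cells and at most two witnesses. Let $M$ be its set of markers, and let $B_1$ be obtained from
  $B$ by removing the markers which do not correspond to a coordinate of a cell. Then $|B_1| \le 4m^2 + 16m^2 + 3$, so $B_1 \in \HH$.
  Also $M \in \HH$ by Claim~1. Markers are related to other elements only through the relations of $\QQ$, and these are determined,
  as above, by $M$ and $B_1$. So $B$ is forced by $M$ and $B_1$. This proves Claim~2.

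  \medskip

  Let $Z_n \cup \{c\}$ and $Z_n \cup \{d\}$ be the extensions of $Z_n$ by one initial observer, where $c$ is red, $d$ is not red,
  and both $N(c)$ and $N(d)$ consist of all the cells of $Z_n$. They belong to $\HH$ by Claim~2, so they have an amalgam over $Z_n$ in $\KK$.
  There $c$ and $d$ are distinct because only one of them is red, and they are not linked because both are initial.
  By (K4) the cells of $Z_n$ have a good labeling. This contradicts the choice of $n$ and proves $(b)$.

  \medskip

  Step 3. We prove $(c)$. Let $Y$ be a minimal set of cells of $Z_n$ with no good labeling.
  Let $A = Y \cup \{c_0\}$, where $c_0$ is an initial observer with $N(c_0) = Y$.
  For an extension $B \in \KK$ of $A$ let $S(B)$ be the set of observers $c$ with $Y \subseteq N(c)$.
  By (K4) the elements of $S(B)$ are pairwise linked. So by (K3) the relation $\to$ is a partial injection on $S(B)$ whose range does not contain $c_0$.

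  Now let $B \in \KK$ be any extension of $A$. Since $B$ is finite, there is a path $c_0 \to c_1 \to \cdots \to c_k$ in $S(B)$, $k \ge 0$,
  such that $c_k$ has no successor in $S(B)$. Add a new observer $d$ which is not initial, with $N(d) = Y$.
  Link it precisely to the elements of $S(B)$, and add the single arrow $c_k \to d$.
  For an observer $e \in B \setminus S(B)$ the set $N(d) \cap N(e)$ is a proper subset of $Y$,
  so we can give $(d,e)$ and $(e,d)$ a good labeling. Any three pairwise linked observers which include $d$ lie in $S(B) \cup \{d\}$,
  so (K3) still holds. We thus get two extensions $B_1, B_2 \in \KK$ of $B$, where $d$ is red in $B_1$ and not red in $B_2$.

  Suppose that $C \in \KK$ is an amalgam of $B_1$ and $B_2$ over $A$. The images of the two paths $c_0 \to \cdots \to c_k \to d$
  lie in $S(C)$ and start at the same observer. Since $\to$ is a partial function on $S(C)$, they coincide.
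  Their last element is then both red and not red. So no extension $B$ of $A$ is as required by the weak amalgamation property.
\end{proof}

\begin{COR}
  For the signature $\Theta$ of Theorem~\ref{thm.main} it is undecidable, given a finite set $\calB$ of finite $\Theta$-structures,
  whether $\Forb(\calB)$ has the amalgamation property. The problem is $\Pi^0_1$-complete.
\end{COR}
\begin{proof}
  Hardness follows from Theorems~\ref{thm.berger} and~\ref{thm.main}. The problem is in $\Pi^0_1$ because for each diagram
  it suffices to inspect the finitely many structures covered by the images of the two factors.
\end{proof}

In particular, the size of a smallest diagram without an amalgam is not bounded by any computable function of $\calB$.

\begin{COR}
  Lachlan's problem is undecidable for the signature $\Theta$: no algorithm decides, given finite sets $\calA$ and $\calB$ of finite
  $\Theta$-structures, whether there is a countable homogeneous structure which embeds all the members of $\calA$ and no member of $\calB$.
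  This remains true if $\calA$ consists of a single structure.
\end{COR}
\begin{proof}
  By \Fraisse's theorem such a structure exists if and only if there is an amalgamation class $\HH$ with
  $\calA \subseteq \HH \subseteq \Forb(\calB)$. For the sets from Theorem~\ref{thm.main} this happens if and only if $\calF$ is solvable.
  By the joint embedding property a search finds a member of $\Forb(\calB)$ which embeds all the members of $\calA$,
  and we may replace $\calA$ by it.
\end{proof}

\begin{COR}
  Let $P$ be any property of hereditary classes which follows from the strong amalgamation property and implies the weak amalgamation property.
  Then it is undecidable, given a finite set $\calB$ of finite $\Theta$-structures, whether $\Forb(\calB)$ has $P$,
  even if $\Forb(\calB)$ is known to have the joint embedding property.
\end{COR}
\begin{proof}
  By parts $(a)$ and $(c)$ of Theorem~\ref{thm.main}, the class computed from $\calF$ has $P$ if and only if $\calF$ is solvable.
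\end{proof}

Two natural questions are not settled by these results. The labelings in (K4) are essentially ternary,
so the proof does not apply to Lachlan's problem for binary signatures. The proof also depends on colorings which cannot be made canonical,
so it does not tell us whether the Ramsey property of $\Forb(\calB)$ is decidable.

\end{document}
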